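# The irreducible components of the global nilpotent cone of a reductive group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected complex reductive group and $C$ a smooth projective curve of genus at least $2$. We classify the irreducible components of the global nilpotent cone in $T^*\mathrm{Bun}_G$. For each nilpotent element $e$, the component group $A_e$ permutes the boundary divisors of a cover of the prehomogeneous space attached to $e$. The components with generic orbit $G.e$ are parameterized by a subgroup of $A_e$, a set of these divisors, and a homotopy class of maps from $C$ to an explicit space. There is no restriction on the type of $G$, on its center, or on the degree. For the orbits $G_2(a_1)$, $F_4(a_3)$ and $E_8(a_7)$, we obtain the components of the Hurwitz spaces of covers of $C$ of degree $3$, $4$ and $5$.

## 1. Introduction

Let $G$ be a connected reductive group over $\mathbb C$ with Lie algebra $\mathfrak g$. Let $C$ be a smooth connected projective curve of genus $g\geqslant 2$ with canonical bundle $\omega$. Write $\mathcal N$ for the global nilpotent cone. This is the stack of pairs $(E,\phi)$, where $E$ is a $G$-bundle on $C$ and $\phi\in H^0(\mathfrak g_E\otimes\omega)$ is nilpotent. It is Lagrangian in $T^*\mathrm{Bun}_G$ ([La], [Fa], [Gi], [BD]), and it gives the singular support condition in the geometric Langlands program. For a nilpotent $e\in\mathfrak g$, let $\mathrm{Irr}_e(\mathcal N)$ be the set of irreducible components on which a general $\phi$ lies generically in $G.e$.

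Beilinson and Drinfeld stratify $\mathcal N$ by nilpotent orbits [BD, Section 2.10], and Ginzburg remarks that their argument could lead to a description of the components [Gi]. What remains is to find the connected components of the strata. For $GL_n$, Bozec [Bo] shows that the irreducible components are indexed by Jordan types together with degrees. The case of $SL_2$ is treated in [Sk]. For work on the components of the semistable locus, which we do not study here, see [BGGH], [Bo] and [Se]. As far as we know, the literature contains no full classification outside type A.

This paper gives the classification for every $G$. To state it, assume for now that the adjoint group $G_{ad}$ is simple. Let $A_e$ be the component group of the centralizer of $e$ in $G_{ad}$. An $\mathfrak{sl}_2$-triple through $e$ gives a Levi subgroup $L$ that acts on a space $\mathfrak g(2)$ with open orbit $L.e$. This orbit has a Galois cover with group $A_e$. In Section 2 we add to the cover a finite $A_e$-set $R_e$ of boundary divisors.

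A pair $(H,J)$ is *admissible* if $H\subset A_e$ is a subgroup and $J\subset R_e$ is an $H$-stable set of divisors whose inertia groups lie in $H$. Keeping only the divisors in $J$ and dividing by $H$, we obtain a smooth $L$-variety. Let $Y_{H,J}$ be its homotopy quotient by $L$.

**Theorem 1.1** (Theorem 2.3). *The set $\mathrm{Irr}_e(\mathcal N)$ is in bijection with the set of $A_e$-orbits of triples $(H,J,\xi)$, where $(H,J)$ is admissible and $\xi$ is a positive homotopy class of maps $C\to Y_{H,J}$.*

Here "positive" means that $\xi$ has positive degree on each boundary divisor and that a certain unramified cover of $C$ is connected. The spaces $Y_{H,J}$ do not depend on $C$, and the classes $\xi$ are computed from $\pi_1$ and $\pi_2$.

The proof turns the problem into one about decorated branched covers of $C$. Components of Hurwitz spaces are classically described by such invariants when there are many branch points (see the theorem of Conway and Parker in [FV], and the comparison with mapping spaces in [EVW]). We need every number of branch points. For this we straighten a homotopy into a braid by crossing changes, in the spirit of Milnor's link homotopy [Mi].

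### 1.1. Corollaries

The parameter set in Theorem 1.1 depends only on the topology of $C$. When $e$ is even and $A_e$ is abelian, there is exactly one component of each degree in the interior of the natural cone (Corollary 2.4). In general, the degree is far from determining the component. The exceptional groups show this most clearly.

**Theorem 1.2** (Theorem 5.2). *Let $e$ be of type $G_2(a_1)$, $F_4(a_3)$ or $E_8(a_7)$ in the corresponding simple group, and let $n=3,4$ or $5$, respectively. Then $\mathrm{Irr}_e(\mathcal N)$ is the set of connected components of the Hurwitz stack of simply branched, possibly disconnected, covers of $C$ of degree $n$.*

We count these components in Corollary 5.3, and we give the complete list for $G_2$ in Example 5.4.

### 1.2. Contents

Section 2 defines the spaces $Y_{H,J}$ and states the main theorem. Section 3 describes $\mathrm{Irr}_e(\mathcal N)$ by smooth sections transverse to the boundary, and reduces the theorem to a topological statement. Section 4 proves this statement for a class of pairs that includes all those with $H$ abelian. Section 5 treats the groups $S_3$, $S_4$ and $S_5$.

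## 2. Boundary divisors and a description of $\mathrm{Irr}_e(\mathcal N)$

Fix a square root $\omega^{1/2}$ of $\omega$. Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple, and let $\mathfrak g=\bigoplus\mathfrak g(i)$ be the grading by $h$. Let $L\subset P$ be the connected subgroups with Lie algebras $\mathfrak g(0)$ and $\mathfrak p=\mathfrak g(\geqslant0)$. We use the following standard facts ([CM], [Ca, Section 13.1], [Vi]).

1. The group $L$ has finitely many orbits on $\mathfrak g(2)$, and $V^\circ:=L.e$ is open.
2. We have $P.e=V^\circ+\mathfrak g(\geqslant 3)$ and $Z_G(e)\subset P$.
3. The group $Z_e:=Z_L(e)$ is the reductive part of $Z_G(e)$, and $A_e=Z_e/Z_e^\circ Z(G)$.
4. If $G_{ad}$ is simple, then $A_e$ is abelian or $S_3$, with two exceptions. It is $S_4$ for $F_4(a_3)$ and $S_5$ for $E_8(a_7)$.

### 2.1. Admissible pairs and the main result

Assume first that $G_{ad}$ is simple. Put
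$$\mathfrak g(2)'=\{v\in\mathfrak g(2):\ \mathrm{ad}\,v:\mathfrak g(-1)\to\mathfrak g(1)\text{ is bijective}\}.$$
Let $V$ be the union of the $L$-orbits of codimension at most $1$ in $\mathfrak g(2)'$. It is open, and $V\setminus V^\circ$ is a disjoint union of smooth hypersurfaces.

Let $\tilde V$ be the normalization of $V$ in the $A_e$-cover $\tilde V^\circ=L/Z_e^\circ Z(G)$ of $V^\circ$. In local coordinates, $\tilde V\to V$ has the form $(z,w)\mapsto(z^k,w)$. Let $R_e$ be the set of irreducible components of $\tilde V\setminus\tilde V^\circ$. For $D\in R_e$, the *inertia group* $I_D\subset A_e$ is the cyclic subgroup that fixes $D$ pointwise.

**Definition 2.1.** A pair $(H,J)$ is *admissible* if $H\subset A_e$ is a subgroup, $J\subset R_e$ is $H$-stable, and $I_D\subset H$ for all $D\in J$. Let $N_J$ be the normal subgroup of $H$ generated by these $I_D$. Set
$$V_{H,J}=\Big(\tilde V^\circ\cup\bigcup_{D\in J}D\Big)\Big/H,\qquad Y_{H,J}=EL\times_LV_{H,J}.$$

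The variety $V_{H,J}$ is étale over $V$. Its *boundary components* are the components of the complement of the open orbit, and they are indexed by $J/H$. We use the same term for the corresponding subspaces of $Y_{H,J}$, and we write $Y^\circ$ for the complement of their union. The map $Y_{N_J,J}\to Y_{H,J}$ is an unramified Galois cover with group $H/N_J$.

We take for $EL$ a highly connected Stiefel manifold, so all these spaces are manifolds. A map to $Y_{H,J}$ from a manifold of dimension at most $3$ classifies an $L$-bundle $E$ together with a section of $E(V_{H,J}):=E\times_LV_{H,J}$.

**Definition 2.2.** A homotopy class $\xi\in[C,Y_{H,J}]$ is *positive* if the following conditions hold.

1. Its intersection number with every boundary component is positive.
2. The pullback of the cover $Y_{N_J,J}$ to $C$ is connected.

If $G_{ad}$ is a product of simple groups $G_i$, we make these definitions factor by factor. Thus $A_e=\prod A_{e_i}$ and $V=\prod V_i$. An admissible pair is a tuple $(H_i,J_i)$, and $Y_{H,J}=EL\times_L\prod V_{H_i,J_i}$. A class is positive if its image in each $[C,Y_{H_i,J_i}]$ is positive.

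**Theorem 2.3.** *For every connected reductive $G$ and every nilpotent $e$, there is a bijection*
$$\mathrm{Irr}_e(\mathcal N)\ \cong\ \{(H,J,\xi):\ (H,J)\text{ admissible},\ \xi\in[C,Y_{H,J}]\text{ positive}\}/A_e .$$

The proof occupies Sections 3 to 5.

### 2.2. Computing the homotopy classes

Write $Y=Y_{H,J}$, and let $Z_H\subset Z_e$ be the preimage of $H$. Then $Y^\circ$ is a classifying space of $Z_H$. Hence $\pi_1(Y)$ is the quotient of the finite group $\pi_0(Z_H)$ by the *meridians*, the small loops around the boundary components.

Every homomorphism $\rho:\pi_1(C)\to\pi_1(Y)$ is induced by a based map. By obstruction theory and Poincaré duality, the based classes that induce $\rho$ form a torsor under the coinvariants $\pi_2(Y)_{\mathrm{im}\,\rho}$. Free classes are the $\pi_1(Y)$-orbits of based classes.

Suppose that $G$ is simple and adjoint, and put $N=N_J$. Then $\pi_1(Y)=H/N$, and $Y_{N,J}$ is the universal cover. Its Gysin sequence reads
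$$\bigoplus_B H_1(B)\to H_2(BZ_N)\to\pi_2(Y)\to\mathbb Z^{J/N}\to N^{ab}\to0.\tag{2.1}$$
Here $B$ runs over the boundary components of $Y_{N,J}$, and the third map records intersection numbers.

The *degree* of a component is the image of $\xi$ in $[C,BL]=\pi_1(L)$. Let $\chi_1,\dots,\chi_r$ be the characters by which $L$ scales the equations of the boundary components of $V$.

**Corollary 2.4.** *Let $G_{ad}$ be simple and $e$ even. Let $d\in\pi_1(L)$ satisfy $\langle\chi_i,d\rangle>0$ for all $i$. Exactly one element of $\mathrm{Irr}_e(\mathcal N)$ has degree $d$ and $H=A_e$. If $A_e$ is abelian, it is the only element of degree $d$.*

*Proof.* The inequalities force $J$ to meet every $A_e$-orbit in $R_e$. If $H=A_e$, then $J=R_e$ and $V_{H,J}=V$. Since $e$ is even, $V$ is the complement of a closed subset of codimension at least $2$ in $\mathfrak g(2)$, so it is $2$-connected. Thus $[C,Y]=[C,BL]$ and $\pi_1(Y)=1$. In particular, the inertia groups generate $A_e$. If $A_e$ is abelian, then $I_D$ depends only on the orbit of $D$. So the inequalities force $N_J=A_e$, and hence $H=A_e$. $\square$

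**Example 2.5.** Let $G=SL_2$ and $e\neq0$. Then $A_e=1$ and $R_e$ has one element. For $J=\emptyset$ we have $Y=B\mu_2$, which gives $2^{2g}$ components. For $J=R_e$ we have $Y=B\mathbb C^\times$, which gives one component for each positive integer.

## 3. A stack of sections and $\mathrm{Irr}_e(\mathcal N)$

In this section, we replace algebraic geometry by topology.

Let $\Sigma$ be a compact connected oriented surface and $E$ a smooth $L$-bundle on it. A smooth section of $E(V)$ or $E(V_{H,J})$ is *transverse* if it sends $\partial\Sigma$ to the open orbit and meets the boundary components transversally and positively. The intersection points are its *zeros*. The *color* of a zero is the boundary component met there.

A transverse section of $E(V_{H,J})$ is *good* if every color occurs and the $H$-cover of the complement of the zeros, pulled back from $\tilde V^\circ$, is connected. We use the same words for maps to $Y_{H,J}$. If $G_{ad}$ is not simple, the conditions are imposed on each factor separately. A *good homotopy* is a homotopy through good sections or maps.

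The theorem rests on three propositions.

**Proposition 3.1.** *The set $\mathrm{Irr}_e(\mathcal N)$ is in bijection with the set of smooth $L$-bundles $E$ on $C$ with a transverse section of $E(V)$, up to isomorphism and homotopy through transverse sections.*

**Proposition 3.2.** *Let $G$ be simple and adjoint, with $A_e\neq S_4,S_5$. Let $(H,J)$ be admissible, and let $E$ be a smooth $L$-bundle on $C$.*

1. *A section of $E(V_{H,J})$ with positive class is homotopic to a good section.*
2. *Two homotopic good sections of $E(V_{H,J})$ are joined by a good homotopy of sections.*

**Proposition 3.3.** *Theorem 2.3 holds when $G$ is simple and $A_e$ is $S_4$ or $S_5$.*

We deduce the theorem now and prove the propositions in turn.

*Proof of Theorem 2.3.* Let $s$ be a transverse section of $E(V)$. For each simple factor, choose a connected component of the pullback of $\tilde V^\circ$, and let $H$ be its stabilizer. Away from its zeros, $s$ lifts to $\tilde V^\circ/H$. A small loop around a zero is a meridian and has a closed lift. So near that zero the lift lies on an unramified sheet of $\tilde V/H\to V$, and it extends.

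Let $J$ consist of the divisors lying over the boundary components that the lift meets. Then $(H,J)$ is admissible and the lift is good. Other choices differ by the action of $A_e$. By Proposition 3.1, the set $\mathrm{Irr}_e(\mathcal N)$ therefore consists of the $A_e$-orbits of triples $(H,J,\eta)$. Here $\eta$ is a bundle with a good section, up to isomorphism and good homotopy.

It remains to show that passing from $\eta$ to its homotopy class is a bijection onto the positive classes. Simple factors of type $F_4$ or $E_8$ have trivial center, so they are direct factors of $G$. The claim is compatible with direct products. By Proposition 3.3, we may thus assume that no $A_{e_i}$ is $S_4$ or $S_5$.

For a fixed $E$, a section of $E(V_{H,J})$ is a tuple of sections, one for each adjoint factor $G_i$. Applying Proposition 3.2 to each factor, we get surjectivity from (1) and injectivity from (2). $\square$

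Let $\mathcal M$ be the stack of algebraic $L$-bundles $E$ on $C$ with a section of $E(\mathfrak g(2)')$ that lies generically in $V^\circ$. The next lemma is essentially the reduction of [BD, Section 2.10].

**Lemma 3.4.** *The stack $\mathcal M$ is smooth, and $\mathrm{Irr}_e(\mathcal N)\cong\pi_0(\mathcal M)$.*

*Proof.* The stack $\mathcal N$ has pure dimension $(g-1)\dim G$. This is the main theorem of [Gi] for semisimple $G$. The general case follows by base change along the smooth map $\mathrm{Bun}_G\to\mathrm{Bun}_{G_{ad}}$.

Let $\mathcal S_e$ be the stack of $P$-bundles $E$ with a section $\phi$ of $\mathfrak g(\geqslant2)_E\otimes\omega$ that lies generically in $P.e$. Its deformation complex is
$$\mathrm{ad}\,\phi:\ \mathfrak p_E\to\mathfrak g(\geqslant2)_E\otimes\omega .$$
The cokernel is a torsion sheaf, so $\mathbb H^2=0$ and $\mathcal S_e$ is smooth. By Riemann–Roch, its dimension is $(g-1)\dim G-\delta$, where
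$$\delta=\deg\mathfrak g(1)_E+(g-1)\dim\mathfrak g(1).$$
Let $\phi_2$ be the image of $\phi$ in $\mathfrak g(2)_E\otimes\omega$. The determinant of $\mathrm{ad}\,\phi_2:\mathfrak g(-1)_E\to\mathfrak g(1)_E\otimes\omega$ is a nonzero section of a line bundle of degree $2\delta$. Hence $\delta=0$ exactly when $\phi_2$ lies in $\mathfrak g(2)'$ everywhere.

We have $G.e=G\times_PP.e$. So a Higgs field that lies generically in $G.e$ determines a $P$-reduction over an open subset of $C$, and this reduction extends uniquely to $C$. Hence $\bigsqcup_e\mathcal S_e\to\mathcal N$, with one $e$ from each orbit, is an equivalence on groupoids of $\mathbb C$-points. Over a chart of finite type, its source is a countable union of varieties. Since $\mathbb C$ is uncountable, $\mathrm{Irr}_e(\mathcal N)$ is the set of connected components of $\mathcal S_e$ with $\delta=0$.

View $h$ as a cocharacter. Conjugation by $h(t)$ on $P$ and the operator $t^{-2}h(t)$ on $\mathfrak g(\geqslant2)$ extend to $t=0$. They deform $(E,\phi)$ to the induced $L$-bundle with the section $\phi_2$. So passing to this graded pair is a bijection on connected components.

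Finally, $h$ is central in $L$, and twisting the $L$-bundle by $h(\omega^{1/2})$ absorbs the factor $\omega$. This identifies the graded pairs with $\delta=0$ with the points of $\mathcal M$. Smoothness of $\mathcal M$ is proved as for $\mathcal S_e$. $\square$

**Lemma 3.5.** *The transverse sections of $E(V)$ form a dense open substack $\mathcal M^{tr}\subset\mathcal M$. Hence $\pi_0(\mathcal M^{tr})=\pi_0(\mathcal M)$.*

*Proof.* Let $K^\bullet=[\mathfrak g(0)_E\to\mathfrak g(2)_E]$ be the deformation complex. For $p\in C$, we again have $\mathbb H^2(K^\bullet(-2p))=0$. So restriction to the divisor $2p$ is a smooth map from $\mathcal M$ to the stack of $1$-jets.

Call a jet bad if its value lies outside $V$, or if its value lies on the boundary and the jet is tangent to it. Bad jets form a closed subset of codimension at least $2$. The bad locus in $\mathcal M\times C$ is therefore closed of codimension at least $2$. Its image in $\mathcal M$ is closed and nowhere dense. $\square$

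*Proof of Proposition 3.1.* Forgetting holomorphic structures maps $\pi_0(\mathcal M^{tr})$ to the set in the statement. We show that this map is bijective, first for simple adjoint $G$.

Let $s_u$, $0\leqslant u\leqslant1$, be a smooth family of transverse sections. Suppose that $s_0$ and $s_1$ are holomorphic for given holomorphic structures on $E$. Near each moving zero, choose a holomorphic coordinate $z$ centered there and a trivialization of $E$. Take both to be smooth in $u$, with the trivialization holomorphic for $u=0,1$.

Choose a smooth family of holomorphic germs $r_u$ with the same value and $\partial/\partial z$-derivative at $0$ as $s_u$, and with $r_u=s_u$ for $u=0,1$. Replace $s_u$ by $r_u+\psi\cdot(s_u-r_u)$. Here $0\leqslant\psi\leqslant1$ vanishes near $0$ and equals $1$ outside a small disc. An equation of the boundary pulls back under $s_u$ to $\alpha z+\beta\bar z+O(|z|^2)$ with $|\alpha|>|\beta|$. Under the new section it pulls back to $\alpha z+\psi\beta\bar z+O(|z|^2)$. So no zeros are created if the disc is small.

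The condition that $s_u$ be holomorphic is a pointwise affine condition on a $\bar\partial$-operator on $E$. It can now be solved near the zeros. It can also be solved locally elsewhere, because there $s_u$ is constant in a suitable trivialization. A partition of unity on $C\times[0,1]$ gives a path of global solutions. We join its ends linearly to the given operators.

Every $\bar\partial$-operator on a curve is integrable, and the resulting pairs are algebraic by GAGA. By Kuranishi's theorem, a continuous family of holomorphic structures is locally induced from a versal deformation. Our path thus lifts locally to continuous paths in charts of $\mathcal M^{tr}$, and it stays in one connected component. This proves injectivity.

The same construction applied to a single section proves surjectivity, since deforming $\psi$ to $1$ is a homotopy through transverse sections.

For general $G$, a $\bar\partial$-operator on $E$ consists of one operator for each simple adjoint factor and one on the induced $G/[G,G]$-bundle. We treat the simple factors as above and interpolate linearly on the last bundle. $\square$

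## 4. Straightening homotopies

In this section $G$ is simple and adjoint. Let $B_1,\dots,B_m$ be the boundary components of $Y=Y_{H,J}$, and put $Y_k=Y^\circ\cup B_1\cup\dots\cup B_k$.

**Definition 4.1.** The pair $(H,J)$ is *tame* if the components can be numbered so that, for each $k$, every conjugate in $\pi_1(Y_{k-1})$ of a meridian $a_k$ of $B_k$ equals $a_k^{\pm1}$.

Every admissible pair with $H$ abelian is tame. For tame pairs we prove a relative form of Proposition 3.2.

**Proposition 4.2.** *Let $(H,J)$ be tame, and let $\Sigma$ be a compact connected oriented surface. The following hold for maps $\Sigma\to Y$, and also for sections of a fixed bundle $E(V_{H,J})$ over $\Sigma$.*

1. *Suppose that $f$ sends $\partial\Sigma$ to $Y^\circ$, has positive intersection number with each $B_k$, and induces a surjection onto $\pi_1(Y)$. Then $f$ is homotopic rel $\partial\Sigma$ to a good map.*
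2. *Let $F$ be a homotopy between good maps that keeps $\partial\Sigma$ in $Y^\circ$. Then some good homotopy agrees with $F$ on $\partial(\Sigma\times[0,1])$.*

For $m\geqslant 1$, write $B=B_m$, $U=Y_{m-1}$ and $a=a_m$. Let $\nu$ be a tubular neighborhood of $B$. We need two local moves.

**Lemma 4.3.** *Let $F$ map a $3$-ball $O$ into $\nu$, transversally to $B$. Let $T\subset O$ be a union of disjoint oriented arcs that agrees with the oriented curve $F^{-1}(B)$ near $\partial O$. Then $F$ can be changed in the interior of $O$ so that $F^{-1}(B)=T$, transversally.*

*Proof.* Identify $\nu$ with the normal bundle of $B$. Its pullback to $O$ is trivial, so $F$ consists of a map $O\to B$ and a complex function. Define a new function near $\partial O\cup T$, using the old function near $\partial O$ and a framing of $T$. The obstruction to extending it without further zeros lies in $H^2(O,\partial O\cup T)\cong H^1(T,\partial T)$. A change of framing removes this obstruction. $\square$

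**Lemma 4.4.** *Let $f$ map a disc $\Delta$ to $Y$. Suppose that $f$ meets $B$ in exactly two interior points, transversally and positively. There is a loop of such maps, based at $f$ and fixed on $\partial\Delta$, along which the two points perform a full twist.*

*Proof.* We may first deform $f$ through such maps. Since $B$ is connected, we can arrange that $f$ equals the same normal disc to $B$ on small discs $\Delta_1,\Delta_2$ around the two points. An arc joining the base points of $\partial\Delta_1$ and $\partial\Delta_2$ then maps to a loop $x$ in $U$.

The relation $xax^{-1}=a^{\pm1}$ extends the loops $a$ and $x$ to a map $S\to U$, where $S$ is a torus or a Klein bottle. Let $\Delta'$ be a thin disc neighborhood of the union of $\Delta_1$, $\Delta_2$ and the arc. After a further deformation, $f$ factors through $S$ on the pair of pants $Q=\Delta'\setminus\mathrm{int}(\Delta_1\cup\Delta_2)$.

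Rotate a slightly smaller disc in $\Delta'$, containing $\Delta_1$ and $\Delta_2$, through one full turn. The two points perform a full twist, and $f$ changes by a Dehn twist parallel to $\partial\Delta'$.

Choose disjoint arcs $c_i\subset Q$ from $\partial\Delta'$ to $\partial\Delta_i$. The Dehn twist multiplies their images in $S$ by the image of $\partial\Delta'$. This image lies in the normal subgroup $\langle a\rangle\subset\pi_1(S)$. So the change can be undone by rotating each $\Delta_i$ about its center a suitable number of times. These rotations do not move the two points.

The arcs $c_1,c_2$ cut $Q$ into a disc, and $\pi_2(S)=0$. The resulting map $Q\to S$ is therefore homotopic to the original one rel $\partial Q$. This closes the loop. $\square$

*Proof of Proposition 4.2.* Every modification below is either a homotopy relative to the boundary or a change inside a $3$-ball. Since $\pi_3(BL)=\pi_2(L)=0$, neither alters the relative homotopy class of the projection to $BL$. A homotopy of this projection lifts to $Y$ by parallel transport, without changing the zeros. So it suffices to treat maps.

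We use induction on $m$. The case $m=0$ is trivial, and $U$ is the space attached to a tame pair with $m-1$ boundary components.

We begin with (1). Make $f$ transversal to $B$. If some point $p$ of $f^{-1}(B)$ is negative, then some point $q$ is positive. By surjectivity on $\pi_1$, there is a path from $p$ to $q$ whose image is homotopic in $Y$, rel endpoints, to a path in $B$. Its homotopy class in $\Sigma$ contains an embedded arc that avoids the other points of $f^{-1}(B)$. To find one, drag $p$ along the path by an isotopy until it is close to $q$, and pull back a short segment.

The kernel of $\pi_1(U)\to\pi_1(Y)$ is $\langle a\rangle$, and it comes from $\nu\setminus B$. Hence the part of the arc away from $p$ and $q$ can be pushed into $\nu\setminus B$ within $U$. Now a disc around the arc maps into $\nu$, with winding number zero along its boundary. So we can cancel $p$ and $q$.

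After finitely many steps, $f^{-1}(B)$ is nonempty and all its points are positive. Remove small discs around them to obtain a surface $\Sigma'$. The image of $\pi_1(\Sigma')$ in $\pi_1(U)$ contains $a$ and surjects onto $\pi_1(U)/\langle a\rangle$, so it is all of $\pi_1(U)$. The induction hypothesis applies to $\Sigma'\to U$.

We turn to (2). Make $F$ transversal to $B$, and let $T=F^{-1}(B)\subset\Sigma\times[0,1]$. All zeros at both ends are positive. So the oriented curve $T$ consists of circles and of arcs that run from the bottom to the top. There is at least one arc.

**Step 1: Remove the circles.** The map $\pi_1((\Sigma\times[0,1])\setminus T)\to\pi_1(U)$ is onto, because the bottom map is good. So we can join a point near a given circle to a point near an arc by a path whose image is homotopic in $U$, rel endpoints, into $\nu\setminus B$. We take the path to be embedded.

After a homotopy that does not change $T$, a ball containing this path and two short pieces of $T$ maps into $\nu$. By Lemma 4.3, we can reconnect the start of each piece to the end of the other. This merges the circle into the arc.

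**Step 2: Make the arcs a braid.** Each arc is homotopic, rel endpoints, to the graph of a path in $\Sigma$. By general position, $T$ is related to a braid by ambient isotopies and finitely many crossing changes. An isotopy is realized by precomposing $F$.

A crossing change takes place in a ball $\Delta\times[0,1]$ in which both strands run upward, and it inserts a full twist or its inverse. Make $F$ independent of the height on a smaller such ball. Then insert the loop of Lemma 4.4 or its inverse. This realizes the crossing change.

**Step 3: Induction.** Now $T$ is a braid, so every slice of $F$ meets $B$ transversally and positively. The complement of a thin neighborhood of $T$ is a product $\Sigma'\times[0,1]$. On it, $F$ is a homotopy between good maps to $U$ that keeps $\partial\Sigma'$ in $Y^\circ$. The induction hypothesis finishes the proof. $\square$

## 5. Cases where $A_e$ is not abelian

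We keep $G$ simple and adjoint. A connected cover of a smooth projective curve is *primitive* if it factors through no nontrivial unramified cover. We use the theorem of Gabai and Kazez ([GK]; see [Bu, Section 1.1] for this formulation):

*The Hurwitz space of primitive simply branched covers of a fixed smooth projective curve, with a given degree and a given positive number of branch points, is connected.*

### 5.1. The group $S_3$

Put $\Lambda=\pi_1(Z_e^\circ)=\pi_2(Y^\circ)$.

**Lemma 5.1.** *If $A_e=S_3$, the map $\Lambda_{S_3}\to\pi_1(G)$ is injective.*

*Proof.* There are ten such orbits [Ca, Section 13.1]. Five are distinguished, and for them $\Lambda=0$. The other five are as follows.

| $G$ | $E_6$ | $E_7$ | $E_8$ | $E_8$ | $E_8$ |
|---|---|---|---|---|---|
| $e$ | $D_4(a_1)$ | $D_4(a_1)$ | $D_4(a_1)$ | $D_4(a_1)+A_1$ | $E_7(a_5)$ |
| type of $Z_e^\circ$ | $T_2$ | $3A_1$ | $D_4$ | $3A_1$ | $A_1$ |

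Let $M$ be a Levi subgroup that contains the $\mathfrak{sl}_2$-triple and in which $e$ is distinguished. In the last four cases, the roots orthogonal to those of $M$ form a Levi subsystem of the listed type. Its root subgroups centralize the triple, so they generate $Z_e^\circ$. Thus $Z_e^\circ$ is the derived group of a Levi subgroup, and $\Lambda$ itself injects into $\pi_1(G)$.

In type $E_6$, we have $Z_e^\circ=Z(M)^\circ$. The group $N_G(M)/M\cong S_3$ acts faithfully on this torus and preserves the $M$-orbit of $e$. So a $3$-cycle in $A_e$ acts nontrivially on $\Lambda\cong\mathbb Z^2$, and $|\Lambda_{S_3}|\leqslant3$. On the other hand, $\Lambda$ contains a minuscule coweight, so it surjects onto $\pi_1(G)=\mathbb Z/3$. $\square$

*Proof of Proposition 3.2.* By Proposition 4.2, we may assume that $(H,J)$ is not tame. Then $H=S_3$. If some $I_D$ with $D\in J$ has order $3$, numbering its component first shows that the pair is tame. The pair is also tame if all these $I_D$ are trivial. So they all have order at most $2$, and at least one has order $2$.

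Call a color *ramified* if its inertia groups are nontrivial. Let $J_0\subset J$ be the set of divisors with trivial inertia, and put $U=Y_{H,J_0}$. The pair $(H,J_0)$ is tame, $\pi_1(U)=S_3$, and $Y$ is simply connected.

**Step 1: Standard maps.** Since $H_2(S_3)=0$, the map $\Lambda\to H_2(Y^\circ)$ is onto. We have $[C,Y]=\pi_2(Y)$. By (2.1), the intersection numbers of a class $\xi$ with the ramified colors have even sum. Moreover, two classes with the same intersection numbers differ by an element of $\Lambda$.

Let $\xi$ be positive, and let $c\subset C$ be a nonseparating simple closed curve. As $g\geqslant2$, we can write $C=\Sigma_0\cup\Sigma_1$, with $\Sigma_0$ a one-holed torus and $c\subset\Sigma_1$. Define a map $C\to Y$ as follows.

- On $\Sigma_0$, it factors through a loop that represents a $3$-cycle, and its monodromy is this $3$-cycle on one generator.
- On $\Sigma_1$, it is constant outside a disc disjoint from $c$.
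- In this disc, it has the prescribed number of zeros of each color. All ramified zeros have the same monodromy $t$, a transposition.

Such a map exists by the parity condition. Adding a sphere from $\Lambda$ inside the disc, we obtain a good map of class $\xi$. We call it *standard for $c$*. This proves (1).

**Step 2: Good maps $f_0,f_1$ of class $\xi$ are joined by a good homotopy of maps.** Each $f_i$ defines a primitive simply branched triple cover of $C$. By the theorem of Gabai and Kazez, the two covers become isomorphic after we precompose $f_1$ with an isotopy of $C$. The cube of a half twist exchanges two branch points and preserves the cover, because two transpositions in $S_3$ satisfy the braid relation. So we may also assume that the colors of the branch points agree.

Deform $f_1$ through good maps so that it equals $f_0$ on a small disc around each branch point. On the boundary of such a disc, the isomorphism of covers is an element of the centralizer of a transposition. This centralizer is generated by the transposition itself. After rotating the disc if necessary, the isomorphism is the identity there.

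Let $\Sigma$ be the complement of these discs. The maps $f_0,f_1:\Sigma\to U$ are now homotopic rel $\partial\Sigma$ on the $1$-skeleton. The remaining obstruction is a class
$$\lambda\in H^2(\Sigma,\partial\Sigma;\pi_2(U))=\pi_2(U)_{S_3}.$$
The Gysin sequence of the universal cover of $U$ gives an exact sequence
$$\Lambda_{S_3}\to\pi_2(U)_{S_3}\to\mathbb Z^{J_0/H}\to0.$$
The two maps have equal intersection numbers, so $\lambda$ comes from $\Lambda_{S_3}$. They induce isomorphic $G$-bundles, so $\lambda$ maps to zero in $\pi_1(G)$. Lemma 5.1 gives $\lambda=0$. Proposition 4.2(2), applied to $(H,J_0)$ and $\Sigma$, now provides the good homotopy.

**Step 3: Passing to sections.** The abelian group $\pi_0\mathrm{Aut}(E)=H^1(C,\pi_1(L))$ acts on the good homotopy classes of sections of class $\xi$. By Step 2 the action is transitive, so all these classes have the same stabilizer $\Theta$.

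Put $W=V_{H,J}$, and let $K$ be the kernel of $\pi_1(L)\to H_1(W)$. If $\gamma s$ is homotopic to $s$, then restricting to loops in $C$ shows that $\gamma\in H^1(C,K)$. So (2) follows once we prove $H^1(C,K)\subset\Theta$.

The group $H^1(C,K)$ is generated by automorphisms $\gamma$ that are supported on an annulus around a nonseparating curve $c$ and run through a loop $\kappa\in K$ across the annulus. Let $s$ be a section that is standard for $c$. Over $\Sigma_1$, it lifts to a good section $s'$ of $E(W')$, where $W'=V_{\langle t\rangle,J'}$ for some $J'\subset J$.

The fundamental group of the open orbit $W^\circ$ is a central extension of $S_3$ by $\pi_1(L)/\mathrm{im}\,\Lambda$. The subgroup $\pi_1(W'^\circ)$ is the preimage of $\langle t\rangle$. Since $H_2(S_3)=0$ and $\langle t\rangle\cong S_3^{ab}$, the map $\pi_1(W'^\circ)\to H_1(W^\circ)$ is an isomorphism. The étale map $W'\to W$ sends meridians to meridians, and its image meets every boundary component. Hence $\pi_1(W')\cong H_1(W)$.

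It follows that $\kappa$ gives a contractible loop in $W'$. Since $s'$ is constant near $c$, the sections $\gamma s'$ and $s'$ are homotopic rel $\partial\Sigma_1$. The pair $(\langle t\rangle,J')$ is tame, so Proposition 4.2(2) joins them by a good homotopy rel $\partial\Sigma_1$. Project this homotopy to $W$ and keep it constant on $\Sigma_0$. We conclude that $\gamma\in\Theta$. $\square$

### 5.2. The groups $S_4$ and $S_5$, and Hurwitz spaces

Let $e$ be of type $G_2(a_1)$, $F_4(a_3)$ or $E_8(a_7)$. Then $e$ is even, and $Z_e=S_n$ with $n=3,4$ or $5$. The space $\mathfrak g(2)$ is, respectively,
$$\mathrm{Sym}^3\mathbb C^2,\qquad\mathbb C^2\otimes\mathrm{Sym}^2\mathbb C^3,\qquad\mathbb C^4\otimes\textstyle\bigwedge^2\mathbb C^5,$$
and $L$ is the image of $GL_2$, $GL_2\times GL_3$ or $GL_4\times GL_5$ in $GL(\mathfrak g(2))$.

These spaces parameterize algebras of rank $n$ ([WY], [CE]). We use the form given in [LVW, Sections 3 and 4]: *the stack of Gorenstein algebras of rank $n$ is an open substack of $[\mathfrak g(2)/L]$.* The connected group used there has the same image in $GL(\mathfrak g(2))$ as $L$. It acts faithfully, because its generic stabilizer $S_n$ has trivial center.

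**Theorem 5.2.** *The set $\mathrm{Irr}_e(\mathcal N)$ is the set of connected components of the stack of simply branched, possibly disconnected, covers of $C$ of degree $n$. It is in bijection with the isomorphism classes of the following data.*

1. *A finite unramified cover $C'\to C$, with connected components $C_i'$.*
2. *Positive integers $k_i$ with $\sum k_i\deg(C'_i/C)=n$.*
3. *A positive even integer $b_i$ for each $i$ with $k_i\geqslant2$.*

*Proof.* The algebra $\mathbb C[x]/(x^2)\times\mathbb C^{n-2}$ has a one-dimensional automorphism group, so its orbit has codimension $1$. Equations of distinct invariant hypersurfaces in a prehomogeneous space have independent characters, and the character group of $L$ has rank one. So there is no other orbit of codimension $1$. A transversal slice to this orbit deforms $x^2=0$ to $x^2=z$. Hence $\mathcal M^{tr}$ is the stack of simply branched covers, and Lemmas 3.4 and 3.5 give the first claim.

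Each connected component of a cover factors through its maximal unramified subcover $C_i'$, by a primitive cover of some degree $k_i$. The number $b_i$ of branch points is even, and it vanishes exactly when $k_i=1$. By the theorem of Gabai and Kazez, these data determine the component of the Hurwitz stack. All data occur: take monodromy $(12)$ at every branch point, $(12\dots k_i)$ on one handle generator, and trivial monodromy on the others. $\square$

*Proof of Proposition 3.3.* The automorphism group of $\mathbb C[x]/(x^2)\times\mathbb C^{n-2}$ has component group $S_{n-2}$. Thus $R_e=S_n/(S_2\times S_{n-2})$ is the set of transpositions, and each divisor has the corresponding transposition as the generator of its inertia group.

If $(H,J)$ is admissible, then $N=N_J$ is the Young subgroup of a partition of $\{1,\dots,n\}$ into blocks, and $J$ is the set of all transpositions in $N$. The group $Q=H/N$ permutes the blocks faithfully, and $H=N\rtimes Q$.

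By Schur's computation of $H_2(S_k)$ and the Künneth formula, $H_2(N)$ is generated by tori whose monodromies are two disjoint transpositions $t,t'$. The element $t'$ stabilizes the divisor indexed by $t$. So such a torus is represented by the normal circle bundle over a loop in a boundary component of $Y_{N,J}$, and it bounds there. The sequence (2.1) now gives
$$\pi_2(Y)=(2\mathbb Z)^{J/N},\qquad\pi_2(Y)_Q=(2\mathbb Z)^{J/H}.$$

Every surjection $\rho:\pi_1(C)\to Q$ lifts to $H$, so it is induced by a map into $Y^\circ$. By Section 2.2, the based classes that induce $\rho$ are classified by their intersection numbers, and these are arbitrary even integers.

An orbit of triples $(H,J,\xi)$ is therefore the following data, up to conjugation:

- a partition into blocks;
- an action of $\pi_1(C)$ on the blocks that preserves their sizes;
- a positive even integer for each orbit of blocks of size at least $2$.

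These are the data of Theorem 5.2. For a given cover, the blocks form a fiber of $C'$, their sizes are the $k_i$, and the intersection numbers are the $b_i$. So the map defined in the proof of Theorem 2.3 is the bijection of Theorem 5.2. $\square$

Let $u_n$ be the number of isomorphism classes of unramified, possibly disconnected, covers of $C$ of degree $n$. The formulas of Frobenius and Burnside give
$$u_2=2^{2g},\qquad u_3=2\cdot6^{2g-2}+4\cdot3^{2g-2}+2\cdot2^{2g-2}.$$

**Corollary 5.3.** *Let $b=\sum b_i$. There are $u_n$ components with $b=0$. For even $b>0$, the numbers of components are as follows.*

| $G_2(a_1)$ | $F_4(a_3)$ | $E_8(a_7)$ |
|---|---|---|
| $2$ | $2^{2g+1}+1+\lfloor b/4\rfloor$ | $2^{2g+1}+u_3+b/2+\lfloor b/4\rfloor$ |

*Proof.* We sort the data by the sizes of the blocks. Sizes $(k,1^{n-k})$ with $k\geqslant2$ contribute $u_{n-k}$, where $u_0=u_1=1$. Sizes $(2,2)$ and $(2,2,1)$ each contribute $2^{2g}-1+\lfloor b/4\rfloor$. Sizes $(3,2)$ contribute $b/2-1$. $\square$

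**Example 5.4.** We list all irreducible components of $\mathcal N$ for $G=G_2$.

1. The zero orbit gives one component, $\mathrm{Bun}_G$.
2. For the orbits $A_1$ and $\tilde A_1$, we have $V=V^\circ$ and $Z_e=SL_2$. Each gives one component.
3. The orbit $G_2(a_1)$ gives $u_3$ components with $b=0$, and two components for each even $b>0$. In genus $2$, we have $u_3=116$.
4. For the regular orbit, $L=(\mathbb C^\times)^2$ acts on $V=\mathbb C^2$ coordinatewise. The components are indexed by $\mathbb Z_{\geqslant0}^2$.
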